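\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{remq}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Ls}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tp}[1]{{}^{t}\!#1}

\title{Hall operators and the integral decomposition theorem\\ for Nakajima varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The common structure of cohomological Hall algebras and Maulik--Okounkov Yangians is governed by the decomposition theorem for Nakajima varieties, which is a statement with rational coefficients. We prove that for every quiver, with or without loops, this theorem holds for $\M(v,w)$ over the integers once the primes $p\le \frac12\dim\M(v,w)+\sum_i v_i$ are inverted. The bound is attained in infinitely many cases. The proof identifies the intersection form of every stratum with the contravariant form on a weight space of a Kac--Moody Weyl module. As a corollary, we obtain linear bounds for the torsion primes in the local intersection cohomology of affine quiver varieties, character varieties and moduli of sheaves on K3 surfaces. For Schubert varieties, such primes are known to grow exponentially.
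\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

This article asks how much of the geometry shared by stable envelopes and cohomological Hall algebras (CoHAs) survives over the integers.

Botta \cite{Bo} assembled the cohomology of all Nakajima varieties of a quiver into one algebra, whose product is the stable envelope of \cite{MO}, and embedded it in a framed CoHA. That work was motivated by the conjecture that the preprojective CoHA is one half of the Maulik--Okounkov Yangian, which has since been proved by Botta--Davison \cite{BD} and Schiffmann--Vasserot \cite{SV}. The structure of both algebras can be read off from the decomposition theorem for the maps
\[
\pi:\M(v,w)\to\M_0(v,w)
\]
from smooth to affine quiver varieties. Davison, Hennecart and Schlegel Mejia \cite{DHS} showed that the summands of $\pi_*\Q$ are built from the intersection complexes of affine quiver varieties. The cohomology of these complexes provides the generators of the Maulik--Okounkov Lie algebra.

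Stable envelopes and Hecke correspondences are cycles with integer coefficients, but the decomposition theorem is rational in nature. For a given map it fails at finitely many primes, and its proofs give no control over them. These primes can be very large: Williamson \cite{Wi} showed that the torsion primes in the intersection cohomology of Schubert varieties of $\mathrm{SL}_r$ grow exponentially with $r$. We prove that this never happens for Nakajima varieties.

\subsubsection{The integral decomposition theorem}

Write $|v|=\sum_i v_i$ and $\dim\M(v,w)=2n$. Each stratum $S$ of $\M_0(v,w)$ carries a local system $\Ls_S$, freely generated by the components of the fibers of $\pi$ that have dimension $n-\frac12\dim S$. Our main result reads as follows.

\begin{thm*}[\ref{main theorem}]
Let $Q$ be any quiver, and let $R$ be a principal ideal domain in which all primes $p\le n+|v|$ are invertible. Then
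\[
\pi_*R[2n]\cong\bigoplus_S\IC(\overline S,\Ls_S\otimes R),
\]
and the stalks and costalks of all summands are free and concentrated in even degrees. If $R$ is a field, this perverse sheaf is semisimple.
\end{thm*}

The theorem fails at $p=n+|v|$, whenever this number is prime, both for $T^*\mathbb P^n$ (where $|v|=1$) and for the resolved $A_m$ singularities (where $n=1$). So neither term of the bound can be dropped.

\subsubsection{Intersection forms and Weyl modules}

The splitting of $\pi_*R$ is controlled by one intersection form for each stratum. The slice to a stratum is again a Nakajima variety, but its quiver usually has loops even when $Q$ has none. Nakajima's construction of Kac--Moody representations \cite{N98} therefore does not apply to it directly.

We show in Theorem \ref{lattice theorem} that loops can be removed without changing the integral form. A vertex of dimension $k$ with one loop may be replaced by a loopless vertex of dimension one with $k$ times as many arrows. A vertex of dimension at least two with at least two loops forces the lattice to vanish. Hence every nonzero intersection form is the contravariant form on a weight space of a Weyl module for an ordinary Kac--Moody algebra. The number $n+|v|$ then appears as a bound for the eigenvalues of Casimir operators.

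\subsubsection{Torsion in intersection cohomology}

The theorem also has consequences for spaces that have no symplectic resolution. We show in Corollary \ref{torsion corollary} that the integral intersection complex of any affine quiver variety $\M_0(d)$ has no $p$-torsion in its stalks or costalks for
\[
p\ge \tfrac12\dim\M_0(d)+2|d|.
\]
In this range, the spaces of generators of the Maulik--Okounkov Lie algebra have the same graded dimension over $\F_p$ as over $\Q$. The bound passes to moduli spaces of objects in $2$-Calabi--Yau categories. For the $\mathrm{GL}_r$ character variety of a surface of genus $g\ge2$, it becomes $p>(g-1)r^2+2r$.

\subsubsection{Earlier work}

The use of intersection forms goes back to de Cataldo--Migliorini \cite{dCM} and, with modular coefficients, to Juteau--Mautner--Williamson \cite{JMW}. For Dynkin quivers, \cite{N98} reduces the problem to Weyl modules of reductive groups. For Hilbert schemes of the plane the forms were computed in \cite{ES}, and the modular theory is studied in \cite{BM}. Contravariant forms in affine type are studied in \cite{BK,Lai}. We know of no earlier explicit bound valid for all quivers.

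Several ideas below are borrowed. Over $\Q$, the shape of Theorem \ref{lattice theorem} is suggested by the generators found in \cite{DHS}. The induction on irreducible components follows Nakajima \cite{N98} and Bozec \cite{Boz}. Lemma \ref{one vertex} is a case of an estimate of Crawley-Boevey \cite{CB3}. Section \ref{forms section} is an arithmetic version of the Kac--Peterson proof that contravariant forms are positive \cite[\S11.7]{Kac}.

\subsection{Further directions}

We do not determine the exact set of exceptional primes for each variety. Theorem \ref{lattice theorem} turns that question into one about Weyl modules. We also do not prove an integral version of the isomorphism between the CoHA and the Yangian. A natural next step would be the analog of our theorem for the map from the stack of preprojective modules to its coarse moduli space.

\section{Set-up}

\subsection{Quivers}

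Let $Q$ be a finite quiver with vertex set $I$ and with $g_i$ loops at the vertex $i$. Let $\alpha_i$ be the coordinate vectors of $\Z^I$, and set
\[
\chi(u,v)=\sum_{i}u_iv_i-\sum_{a:i\to j}u_iv_j,\qquad q(v)=\chi(v,v),\qquad (u,v)=\chi(u,v)+\chi(v,u).
\]
Finite-dimensional modules over the preprojective algebra of any quiver satisfy \cite[Lemma 1]{CB1}
\begin{equation}\label{ext formula}
\dim\Ext^1(V,V')=\dim\Hom(V,V')+\dim\Hom(V',V)-(\dim V,\dim V').
\end{equation}
We write $\M_0(d)$ for the affine variety of semisimple modules of dimension $d$. All varieties are complex and reduced.

\subsection{Nakajima varieties}

\subsubsection{}
Given $w\in\N^I$, add to $Q$ a vertex $\infty$ and $w_i$ arrows $\infty\to i$, and let $\Pi$ be the preprojective algebra of the result. A $\Pi$-module of dimension $\alpha_\infty+v$ is \emph{stable} if it is generated by its line at $\infty$. Equivalently, it is a quotient $\Pi e_\infty/N$, and its isomorphism class determines $N$.

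The stable modules form the Nakajima variety $\M(v,w)$. It is either empty or smooth and symplectic of dimension $2n(v)$, where $n(v)=w\cdot v-q(v)$. Semisimplification is a projective map $\pi:\M(v,w)\to\M_0(v,w)$. Its central fiber $L(v)=\pi^{-1}(0)$ consists of the nilpotent stable modules.

Adding scalars to the loops affects neither the relations nor stability. Hence $\M(v,w)$ is the product of an affine space with the subvariety $\M^\circ(v)$ where all loops are traceless. The latter is symplectic of dimension $2n^\circ(v)$, where
\[
n^\circ(v)=n(v)-\sum_{i\,:\,v_i>0}g_i .
\]
The scaling action shows that $L(v)\subset\M^\circ(v)$ is a homotopy equivalence. We define
\[
H(v)=H_{2n^\circ(v)}(L(v),\Z),\qquad \langle x,y\rangle=(-1)^{n^\circ(v)}\,x\cdot y,
\]
where the intersection number is taken in $\M^\circ(v)$.

\subsubsection{}
We use two known facts, both valid for quivers with loops.

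\begin{itemize}
\item[(L)] \emph{Local structure} (\cite[\S2.7]{N09}, \cite[Theorem 3.2]{BC}; see also \cite{CB3}). Stratify $\M_0(v,w)$ by the dimensions and multiplicities of the simple summands. Let $y=T_0\oplus\bigoplus_{j=1}^tT_j^{m_j}$ be a point of a stratum $S$, where the $T_j$ are distinct simple modules of dimensions $d_j$ and $T_0$ is nonzero at $\infty$. Let $Q_y$ be the quiver with vertices $1,\dots,t$, with $1-q(d_j)$ loops at $j$, with $-(d_i,d_j)$ arrows between $i\neq j$, and with framing $-(d_0,d_j)$ at $j$. Over an analytic neighborhood of $y$, the map $\pi$ is isomorphic to the product of $\mathrm{id}_S$ with the semisimplification map of $\M^\circ_{Q_y}(m)$, restricted over a neighborhood of the origin.

\item[(E)] \emph{Evenness} (\cite{MN}; see also \cite[\S7]{N01}). The cohomology of $\M(v,w)$ with coefficients in $\Z$ or $\F_p$ is generated by tautological classes. In particular, $H_*(L(v),\Z)$ is free and vanishes in odd degrees.
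\end{itemize}

Both facts also hold for other generic stability conditions, and for unframed varieties with indivisible dimension vector. The local model in (L) then carries the induced stability condition. We need this generality only in Corollary \ref{unframed corollary}.

\subsection{Intersection complexes}

Let $R$ be a principal ideal domain. The complex $\IC(\overline S,\Ls)$ is the extension of $\Ls[\dim S]$ given by Deligne's formula. It is characterized by the \emph{strict support conditions}: for each stratum $i:T\hookrightarrow\overline S\setminus S$, its $i^*$ lies in degrees $<-\dim T$ and its $i^!$ lies in degrees $>-\dim T$. We recall the splitting criterion of \cite{dCM,JMW}.

\begin{lma}\label{splitting lemma}
Suppose that for each local model in \textup{(L)} the fiber $L(m)$ has no homology above degree $2n^\circ(m)$, and that the form on $H(m)\otimes R$ is perfect. Then $\pi_*R[2n]\cong\bigoplus_S\IC(\overline S,\Ls_S\otimes R)$, where $\Ls_S$ is the local system with stalk $H(m)$.
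\end{lma}

\begin{proof}
Set $K=\pi_*R[2n]$. Suppose that the claim is known on an open union of strata, and add a stratum $i:S\hookrightarrow U$ that is closed in the enlarged open set $U$. Let $s=\dim S=2n-2n^\circ(m)$. By (L), the cohomology sheaves of $i^*K$ and $i^!K$ in degree $k-s$ are local systems, with stalks
\begin{equation}\label{stalks}
H^{2n^\circ(m)+k}(L(m),R)\qquad\text{and}\qquad H_{2n^\circ(m)-k}(L(m),R).
\end{equation}
The first group vanishes for $k>0$ and the second for $k<0$. Truncation and adjunction give maps
\[
i_*\mathcal H^{-s}(i^!K)[s]\to K|_U\to i_*\mathcal H^{-s}(i^*K)[s].
\]
Their composition is the intersection form, so it is an isomorphism. Thus $K|_U=i_*(\Ls_S\otimes R)[s]\oplus K'$, where $K'$ satisfies the strict support conditions along $S$. This makes $K'$ the intermediate extension of $K|_{U\setminus S}$.
\end{proof}

\subsection{Kac--Moody algebras}

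Let $\g$ be the Kac--Moody algebra of a symmetric generalized Cartan matrix. It has Chevalley generators $e_i,f_i,h_i$, an invariant form $(\,\cdot\,|\,\cdot\,)$ with $(e_i|f_i)=1$, a Weyl group $W$ and a Weyl vector $\rho$. We view $b\in\N^I$ as an element of the root lattice, of height $|b|$. Let $U_\Z$ be the ring generated by the divided powers of the $e_i$ and $f_i$.

For a dominant integral weight $\lambda$, let $V(\lambda)$ be the irreducible module with highest weight vector $x_\lambda$. The \emph{Weyl module} $V_\Z(\lambda)=U_\Z x_\lambda$ is spanned by the monomials in the divided powers of the $f_i$ applied to $x_\lambda$. The \emph{contravariant form} is the symmetric form for which $\langle x_\lambda,x_\lambda\rangle=1$ and $e_i$ is adjoint to $f_i$. It is nondegenerate over $\Q$ and takes integer values on $V_\Z(\lambda)$.

\section{Hall operators on top homology}

\subsection{Components of the central fiber}

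\subsubsection{}
Let $\mathcal N_l$ be the stack of nilpotent modules of dimension $l\ge1$ over the preprojective algebra of the quiver with one vertex and $g$ loops. For $g=0$ it has dimension $-l^2$.

\begin{lma}\label{one vertex}
If $g\ge1$, then $\dim\mathcal N_l\le(g-1)l(l-1)-1$.
\end{lma}

\begin{proof}
Let $T$ be the nilpotent simple module. Stratify $\mathcal N_l$ by the dimensions $m_1,m_2,\dots$ of the layers of the socle series, and consider the map $V\mapsto V'=V/\operatorname{soc}V$ on a stratum. Its fiber is open in the quotient of $\Ext^1(V',T^{m_1})$ by the group $\Hom(V',T^{m_1})\rtimes\mathrm{GL}_{m_1}$. By \eqref{ext formula}, this quotient has dimension
\[
m_1\bigl(m_2+(2g-2)(l-m_1)\bigr)-m_1^2 .
\]
Iterating, the stratum has dimension at most
\[
(g-1)\Bigl(l^2-\sum_sm_s^2\Bigr)-\sum_s(m_s^2-m_sm_{s+1}).
\]
Now $\sum m_s^2\ge l$. The last sum is a positive definite integral quadratic form in the $m_s$, so it is at least $1$.
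\end{proof}

\subsubsection{}
For a stable module $V$ and $i\in I$, let $V^{(i)}$ be the largest submodule of $V$ supported at $i$, and set $\varepsilon_i(V)=\dim V^{(i)}$. For an irreducible subvariety $Z\subset L(v)$, let $\varepsilon_i(Z)$ be the generic value of $\varepsilon_i$ on $Z$. If $v\ne0$, then $\varepsilon_i(Z)>0$ for some $i$, because the socle of a nilpotent stable module is nonzero and vanishes at $\infty$. We call a component of $L(v)$ \emph{top} if it has dimension $n^\circ(v)$.

\begin{lma}\label{component lemma}
We have $\dim L(v)\le n^\circ(v)$. Let $Z$ be a top component with $l=\varepsilon_i(Z)>0$, and let $Z'$ be the closure of the set of modules $V/V^{(i)}$ for general $V\in Z$. Then:
\begin{enumerate}
\item $Z'$ is a top component of $L(v-l\alpha_i)$, and $\varepsilon_i(Z')=0$;
\item if $g_i\ge1$, then $l=v_i$ and $(g_i-1)(v_i-1)=0$.
\end{enumerate}
\end{lma}

\begin{proof}
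We use induction on $|v|$, the case $v=0$ being trivial. Let $Z$ be any component with $l=\varepsilon_i(Z)>0$. Put $v'=v-l\alpha_i$, $g=g_i$ and $r=w_i-(v',\alpha_i)$.

The module $V'=V/V^{(i)}$ is stable and has no nonzero submodule supported at $i$. Hence $\Hom(V',T)=\Hom(T,V')=0$ for every module $T$ of dimension $l\alpha_i$, and \eqref{ext formula} gives $\dim\Ext^1(V',T)=lr$. The modules $V$ with a given quotient $V'$ therefore lie in a vector bundle of rank $lr$ over $\mathcal N_l$. So
\begin{equation}\label{dimension estimate}
\dim Z\le\dim Z'+lr+\dim\mathcal N_l\le n^\circ(v')+lr+\dim\mathcal N_l .
\end{equation}
Let $\delta=1$ if $v'_i=0$, and $\delta=0$ otherwise. By definition,
\[
n^\circ(v)-n^\circ(v')=lr+(g-1)l^2-g\delta .
\]
If $g=0$, the right side of \eqref{dimension estimate} equals $n^\circ(v)$. If $g\ge1$, Lemma \ref{one vertex} bounds it by
\[
n^\circ(v)-(g-1)l-1+g\delta .
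\]
This is less than $n^\circ(v)$ when $\delta=0$, and equals $n^\circ(v)-(g-1)(l-1)$ when $\delta=1$. The dimension bound follows. For a top component all these inequalities are equalities, which gives (1) and (2).
\end{proof}

Thus the top components form a basis of $H(v)$. By (L), the map $\pi$ is semismall. The decomposition theorem over $\Q$ then implies that the form on $H(v)\otimes\Q$ is nondegenerate \cite{dCM,JMW}.

\subsection{Hecke correspondences}\label{hecke section}

\subsubsection{}
In this subsection every vertex has at most one loop. For each vertex $j$ with a loop we fix an integer $k_j\ge1$ and set $\beta_j=k_j\alpha_j$. For a loopless vertex $i$ we set $\beta_i=\alpha_i$. We consider only \emph{admissible} dimension vectors, namely those of the form $u=\sum c_i\beta_i$ with $c_i\in\N$ and with $c_j\le1$ at every vertex with a loop.

If $u$ and $u+\beta_i$ are admissible, let
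\[
P_i\subset\M^\circ(u)\times\M^\circ(u+\beta_i)
\]
be the variety of pairs $(V',V)$ such that $V'$ is the quotient of $V$ by a nilpotent submodule of dimension $\beta_i$. These are among the correspondences through which the preprojective CoHA acts \cite{YZ}. They are proper over both factors and preserve the central fibers. We write $\tp{P_i}$ for the transpose and $\circ$ for convolution of cycles.

\subsubsection{Vertices without loops}
Let $i$ be loopless, and define $P_i^{(l)}$ in the same way, using submodules of dimension $l\alpha_i$. Put $r=w_i-(u,\alpha_i)$. The variety $P_i^{(l)}$ is smooth and Lagrangian. Over the open set $\{\varepsilon_i=0\}\subset\M^\circ(u)$ it is a Grassmannian bundle, which maps isomorphically onto the locus $\{\varepsilon_i=l\}$. Moreover,
\begin{equation}\label{rank one}
\underbrace{P_i\circ\dots\circ P_i}_{l}=\pm\, l!\,P_i^{(l)},\qquad
\tp{P_i}\circ P_i-P_i\circ\tp{P_i}=(-1)^{r-1}r\,\Delta_{\M^\circ(u)} .
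\end{equation}
These facts are due to Nakajima, see \cite[\S\S9--10]{N98} and \cite[\S\S11--12]{N01}. They are stated there for quivers without loops, but they involve only the vertex $i$. They come from the corresponding facts for cotangent bundles of Grassmannians, by Hamiltonian reduction with respect to the freely acting gauge groups of the other vertices. Loops at those vertices play no role.

\subsubsection{Vertices with one loop}
Let $j$ have a loop, let $u_j=0$, and put $k=k_j$ and $r=w_j-(u,\alpha_j)$. Let $G$ be the variety $\M^\circ(k)$ for the Jordan quiver with framing $r$, and let $F\subset G$ be its central fiber.

A point of $F$ is a pair of commuting nilpotent endomorphisms of $\C^k$ together with $r$ vectors that generate $\C^k$, up to conjugation. The variety of commuting nilpotent pairs is irreducible of dimension $k^2-1$ \cite{Ba2}. So $F$ is irreducible of dimension $kr-1$ for $r\geq 1$, and empty for $r=0$. Its self-intersection in $G$ is
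\begin{equation}\label{punctual}
F\cdot F=(-1)^{kr-1}kr,
\end{equation}
by \cite{ES} for $r=1$ and by \cite{Ba1} in general.

The correspondence $P_j$ embeds in $\M^\circ(u+\beta_j)$. Its image is the locus where the loops at $j$ are nilpotent and all other arrows leaving $j$ vanish. The other projection $P_j\to\M^\circ(u)$ is a locally trivial bundle with fiber $F$. Since $n^\circ(u+\beta_j)-n^\circ(u)=kr-1$, the variety $P_j$ has half the dimension of the product. It is also isotropic, because commuting nilpotent pairs lie in the conormal bundles of the nilpotent orbits. Hence $P_j$ is Lagrangian. It is smooth wherever the loops form a smooth point of the variety of commuting nilpotent pairs.

\begin{lma}\label{constant lemma}
On $\M^\circ(u)$ we have $\tp{P_j}\circ P_j=(-1)^{kr-1}kr\,\Delta$.
\end{lma}

\begin{proof}
Since $P_j$ embeds in $\M^\circ(u+\beta_j)$, the convolution is supported on the diagonal. Its multiplicity at a point $x$ is the intersection number $F_x\cdot P_j$ in $\M^\circ(u+\beta_j)$, where $F_x$ is the fiber of $P_j$ over $x$.

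Put $G'=\prod_{i\ne j}\mathrm{GL}(u_i)$. A point of $\M^\circ(u+\beta_j)$ is a $G'$-orbit of pairs $(z,\xi)$, where $z\in G$ records the arrows incident to $j$ and $\xi$ records the others. They satisfy the moment map equation $\mu(z)+\mu(\xi)=0$ for $G'$. Let $U$ be the open set where the arrows in $\xi$ alone generate all spaces at the vertices $i\ne j$ from the framing. It contains $P_j$.

The group $G'$ acts freely on such $\xi$, so $\xi\mapsto\mu(\xi)$ is a submersion there. Hence $(z,\xi)\mapsto z$ defines a smooth morphism $U\to[G/G']$. The preimage of $F$ is $P_j$, and the restriction of this morphism to $F_x$ lifts to an isomorphism onto $F\subset G$. Therefore $F_x\cdot P_j=F\cdot F$, and \eqref{punctual} applies.
\end{proof}

\subsubsection{Distinct vertices}

\begin{lma}\label{commutation lemma}
For distinct vertices $i$ and $j$, with or without loops, we have $\tp{P_i}\circ P_j=P_j\circ\tp{P_i}$ as cycles on $\M^\circ(u+\beta_i)\times\M^\circ(u+\beta_j)$.
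\end{lma}

\begin{proof}
Identify a stable module with its kernel in $\Pi e_\infty$. The left side is computed on the fiber product of triples $N_1\supset N\subset N_2$, where $N_1/N$ and $N_2/N$ are nilpotent of dimensions $\beta_j$ and $\beta_i$. The right side is computed on the fiber product of triples $N_1\subset N_0\supset N_2$, where $N_0/N_1$ and $N_0/N_2$ are nilpotent of dimensions $\beta_i$ and $\beta_j$. The vectors $\beta_i$ and $\beta_j$ have disjoint supports, so
\begin{equation}\label{lattice of kernels}
N=N_1\cap N_2,\qquad N_0=N_1+N_2 .
\end{equation}
Hence both fiber products map bijectively onto the same variety $Y$ of pairs $(N_1,N_2)$. It suffices to show that both are transverse at a general point of each component of $Y$, since then both cycles equal $[Y]$.

If $j$ has a loop, the second description presents $Y$ as a bundle over $P_i$ with fiber $F$. At a general point of $Y$, the loops at $j$ thus form a smooth point of the variety of commuting nilpotent pairs. The same holds for $i$. So all four correspondences are smooth at the points in question.

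Consider two smooth Lagrangian correspondences with a common factor. Their projections to that factor fail to be transverse exactly when there is a nonzero tangent vector $\eta$ to it such that $(0,\eta)$ is tangent to both correspondences. For the left side, $\eta$ would be a first-order deformation of $N$ contained in the constant families $N_1$ and $N_2$. For the right side, it would be a first-order deformation of $N_0$ containing them. By \eqref{lattice of kernels}, either deformation is trivial.
\end{proof}

\subsection{Top homology as a Weyl module}

Let $Q$ be arbitrary again. After discarding vertices, we may assume that $v_i>0$ for all $i$.

\begin{thm}\label{lattice theorem}
If some vertex has $g_i\ge2$ and $v_i\ge2$, then $H(v)=0$. Otherwise, set $\beta_i=v_i\alpha_i$ if $g_i\ge1$ and $\beta_i=\alpha_i$ if $g_i=0$, and write $v=\sum b_i\beta_i$. Let $\g$ be the Kac--Moody algebra with Cartan matrix
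\[
a_{ii}=2,\qquad a_{ij}=(\beta_i,\beta_j)\quad(i\ne j),
\]
and let $\lambda$ be a weight with $\lambda(h_i)=w\cdot\beta_i$. Then there is an isometry of lattices
\[
H(v)\cong V_\Z(\lambda)_{\lambda-b},
\]
and $n^\circ(v)=(\lambda|b)-\frac12(b|b)$.
\end{thm}

\begin{proof}
The first claim follows from Lemma \ref{component lemma} by induction on $|v|$. In the remaining case, $q(\beta_i)+g_i=1$ for every $i$, and $b_i=1$ whenever $g_i\geq 1$. This gives the formula for $n^\circ(v)$.

Traceless loops at a vertex of dimension one are zero, so we may delete them. We are then in the setting of Section \ref{hecke section}, with $k_j=v_j$. Define operators
\[
f_i=(-1)^{\chi(\beta_i,u)}P_i:H(u)\to H(u+\beta_i),
\]
\[
e_i=(-1)^{\chi(\beta_i,u)+n^\circ(u+\beta_i)-n^\circ(u)}\,\tp{P_i}:H(u+\beta_i)\to H(u),
\]
and let $e_i$ be zero on $H(u)$ when $u_i=0$. By the projection formula, $e_i$ is adjoint to $f_i$.

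\emph{Relations.} For $i\ne j$, the signs attached to $e_if_j$ and $f_je_i$ differ by the parity of
\[
\chi(\beta_i,\beta_j)+\chi(\beta_j,\beta_i)-(\beta_i,\beta_j)=0 .
\]
So $e_if_j=f_je_i$ by Lemma \ref{commutation lemma}. Next, let $u=\sum c_i\beta_i$ be such that $u+\beta_i$ is admissible. By \eqref{rank one} and Lemma \ref{constant lemma}, on $H(u)$ we have
\[
e_if_i-f_ie_i=w\cdot\beta_i-(u,\beta_i)=(\lambda-c)(h_i).
\]

\emph{Generation.} By \eqref{rank one}, the divided powers of $f_i$ at loopless vertices preserve the lattices. We claim that $H(u)$ is spanned over $\Z$ by monomials in divided powers applied to $1\in H(0)$. We use induction on $|u|$. Let $Z$ be a top component with $l=\varepsilon_i(Z)>0$, and let $Z'$ be as in Lemma \ref{component lemma}.

If $i$ has a loop, then $l=k_i$. The preimage of $Z'$ in $P_i$ is irreducible of dimension $n^\circ(u)$ and contains $Z$. Hence $[Z]=\pm f_i[Z']$.

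If $i$ is loopless, the description of $P_i^{(l)}$ over $\{\varepsilon_i=0\}$ gives
\[
\frac{f_i^l}{l!}[Z']=\pm[Z]+\sum_{\varepsilon_i(Z'')>l}a_{Z''}[Z''],\qquad a_{Z''}\in\Z .
\]
Descending induction on $l$ proves the claim.

\emph{Comparison.} The pairing of two monomials of degree $b$ is computed by moving the operators $e_i$ to the right. Each vertex with a loop occurs once in such a monomial, so this computation uses only the relations above. The same relations hold in $V(\lambda)$. Thus $H(v)$ and $V_\Z(\lambda)_{\lambda-b}$ have spanning sets with the same Gram matrix. Both forms are nondegenerate over $\Q$, so matching the monomials defines an isometry.
\end{proof}

\begin{remq}
The theorem inverts no primes. For every $p$, the rank modulo $p$ of the intersection form of a stratum is therefore a weight multiplicity of the simple quotient of $V_\Z(\lambda)\otimes\F_p$.
\end{remq}

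\section{Contravariant forms at large primes}\label{forms section}

\subsection{Casimir eigenvalues}

Fix a symmetric Kac--Moody algebra $\g$ and a prime $p$, and let $A=\Z_{(p)}$. For a dominant integral weight $\lambda$, set
\[
c_\lambda(b)=(\lambda+\rho\,|\,b)-\tfrac12(b|b)=(\lambda|b)-\tfrac12(b|b)+|b| .
\]
If $0\le b'\le b$ and both $\lambda-b$ and $\lambda-b'$ are dominant, then
\begin{equation}\label{monotone}
c_\lambda(b)-c_\lambda(b')=\tfrac12\bigl(b-b'\,\big|\,(\lambda-b)+(\lambda-b')+2\rho\bigr)\ \ge\ |b-b'| .
\end{equation}

\subsection{Root lattices}

Let $\g_\Z$ be the $U_\Z$-submodule of the adjoint representation generated by the $e_i$. It lies in $U_\Z$, because $U_\Z$ is stable under its own adjoint action. Hence $\g_\Z$ is closed under the bracket and acts on every Weyl module. Its component $\g_{\Z,\gamma}$ is a lattice in the root space $\g_\gamma$, and for simple roots and their negatives these lattices are $\Z e_i$ and $\Z f_i$. By invariance, $(\,\cdot\,|\,\cdot\,)$ takes integer values on $\g_\Z$. Put $\g_A=\g_\Z\otimes A$.

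Call a positive root $\gamma$ \emph{good} if the pairing of $\g_{A,\gamma}$ with $\g_{A,-\gamma}$ is perfect. The operators $\exp(e_i)\exp(-f_i)\exp(e_i)$ preserve $\g_\Z$, the Weyl modules and their forms. So goodness is constant on $W$-orbits, and real roots are good. Every positive imaginary root $\eta$ is $W$-conjugate to a positive root $\eta^0\le\eta$ such that $-\eta^0$ is dominant \cite[Proposition 5.2]{Kac}.

\begin{lma}\label{root lemma}
Let $\gamma$ be a positive root such that $-\gamma$ is dominant. If $p>c_0(\gamma)$, then $\gamma$ is good.
\end{lma}

\begin{proof}
We use induction on $|\gamma|$. If $\eta<\gamma$ is a positive imaginary root, then $c_0(\eta^0)\le c_0(\gamma)$ by \eqref{monotone}. So every positive root $\eta<\gamma$ is good, and we may choose dual $A$-bases $e_\eta^a$ and $e_{-\eta}^a$ of $\g_{A,\eta}$ and $\g_{A,-\eta}$. By \cite[Lemma 11.6]{Kac}, every $x\in\g_{-\gamma}$ satisfies
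\begin{equation}\label{adjoint casimir}
2c_0(\gamma)\,x=\sum_{0<\eta<\gamma}\sum_a\,[e_{-\eta}^a,[e_\eta^a,x]] .
\end{equation}

Suppose that $x\in\g_{A,-\gamma}$ pairs into $pA$ with all of $\g_{A,\gamma}$. By invariance, $[e_\eta^a,x]$ pairs into $pA$ with $\g_{A,\gamma-\eta}$. Since $\gamma-\eta$ is either good or not a root, we get $[e_\eta^a,x]\in p\g_A$. Now $p>c_0(\gamma)\ge|\gamma|\ge2$, so $2c_0(\gamma)$ is a unit of $A$. Then \eqref{adjoint casimir} gives $x\in p\g_A$. Hence the pairing is nondegenerate modulo $p$.
\end{proof}

\subsection{Weyl modules}

\begin{propn}\label{weyl proposition}
If $p>c_\lambda(b)$, the contravariant form on $V_\Z(\lambda)_{\lambda-b}\otimes A$ is perfect.
\end{propn}

\begin{proof}
Put $V_A=V_\Z(\lambda)\otimes A$ and $\mu=\lambda-b$. We use induction on $|b|$, and may assume that $\mu$ is a weight of $V(\lambda)$ and that $b\ne0$. Replacing $\mu$ by its dominant $W$-conjugate does not change the lattice or the number $(\lambda|b)-\frac12(b|b)$, and it does not increase $|b|$. So we may also assume that $\mu$ is dominant.

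Let $\eta\le b$ be a positive root. If it is imaginary, then $\lambda-\eta^0$ is dominant, and \eqref{monotone} gives
\[
c_0(\eta^0)\le c_\lambda(\eta^0)\le c_\lambda(b)<p .
\]
By Lemma \ref{root lemma}, all positive roots $\eta\le b$ are thus good. Moreover, if $\mu+\eta$ is a weight, its dominant conjugate is $\lambda-b'$ with $0\le b'\le b-\eta$. By \eqref{monotone} and induction, the form on $V_{A,\mu+\eta}$ is perfect.

Choose dual $A$-bases as before. The Casimir operator \cite[\S2.6]{Kac} gives, for $x\in V_{A,\mu}$,
\[
c_\lambda(b)\,x=\sum_{0<\eta\le b}\sum_ae_{-\eta}^ae_\eta^a\,x .
\]
Suppose that $x$ pairs into $pA$ with $V_{A,\mu}$. The adjoint of $e_\eta^a$ lies in $U_\Z\otimes A$, so $e_\eta^ax$ pairs into $pA$ with $V_{A,\mu+\eta}$. Hence $e_\eta^ax\in pV_A$. By \eqref{monotone} we have $0<c_\lambda(b)<p$, and so $x\in pV_A$.
\end{proof}

\section{The integral decomposition theorem}

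\subsection{Statement}

\begin{thm}\label{main theorem}
Let $Q$ be any quiver, and let $\M(v,w)$ be nonempty of dimension $2n$. Let $R$ be a principal ideal domain in which all primes $p\le n+|v|$ are invertible. Then:
\begin{enumerate}
\item $\pi_*R[2n]\cong\bigoplus_S\IC(\overline S,\Ls_S\otimes R)$.
\item The stalks and costalks of each summand are free and concentrated in even degrees. Their ranks are the same as for $R=\Q$.
\item If $R$ is a field, the perverse sheaf $\pi_*R[2n]$ is semisimple.
\end{enumerate}
\end{thm}

\begin{remq}
For $T^*\mathbb P^n$ we have $|v|=1$, and the form at the origin is $(n+1)$. For the resolved $A_m$ singularity we have $n=1$ and $|v|=m$, and the form is the Cartan matrix, of determinant $m+1$. In both families the determinant equals $n+|v|$. When this number is a prime $p$, statement (1) fails over $\F_p$ by \cite[\S3]{JMW}.
\end{remq}

\subsection{Proof of Theorem \ref{main theorem}: Step one}

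We first prove (1). Let $S$ be a stratum in the image of $\pi$, with local model $(Q_y,m)$. Then
\[
n^\circ(m)=n-\tfrac12\dim S\le n,\qquad |m|\le|v| .
\]
By Lemma \ref{component lemma}, the fiber $L(m)$ has no homology above degree $2n^\circ(m)$. By Theorem \ref{lattice theorem}, the lattice $H(m)$ is either zero or isometric to some $V_\Z(\lambda)_{\lambda-b}$, where $|b|\le|m|$ and
\[
c_\lambda(b)=n^\circ(m)+|b|\le n+|v| .
\]
By Proposition \ref{weyl proposition}, no prime larger than $n+|v|$ divides the determinant of $H(m)$. This determinant is therefore a unit in $R$, and Lemma \ref{splitting lemma} gives (1).

\subsection{Proof of Theorem \ref{main theorem}: Step two}

The stalks and costalks of a summand are direct summands of the groups \eqref{stalks}. By (E), and because the strata have even dimension, they are free and concentrated in even degrees. Apply this to $R_0=\Z[1/(n+|v|)!]$. By freeness, the strict support conditions are preserved under extension of scalars from $R_0$ to $R$ or to $\Q$. So the summands over both rings are obtained from those over $R_0$. This proves (2).

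For (3), it remains to show that each $\Ls_S\otimes R$ is semisimple. Here we use the rational structure theorem of \cite{DHS}, applied to the framed quiver. It implies that every simple summand of $\pi_*\Q[2n]$ occurs in the direct image of the intersection complex, with constant coefficients, of a product of affine quiver varieties. The direct image is taken along a finite map
\[
(T_0,\dots,T_t)\longmapsto T_0\oplus\bigoplus_jT_j^{m_j},
\]
and the general point of each factor is a simple module.

Consequently $\Ls_S\otimes\Q$, and hence $\Ls_S$, becomes trivial on the cover of $S$ that labels the simple summands. The monodromy group of $\Ls_S$ thus has order dividing $|v|!$. This number is invertible in $R$, so Maschke's theorem applies. \qed

\subsection{Application: Torsion in intersection cohomology}

\begin{cor}\label{torsion corollary}
Let $Q$ be any quiver, let $d\in\N^I$, and let $p\ge\frac12\dim\M_0(d)+2|d|$ be a prime. Then the stalks and costalks of $\IC(\M_0(d),\Z)$ have no $p$-torsion. Those of $\IC(\M_0(d),\F_p)$ have the same dimensions as over $\Q$, and so does the global intersection cohomology.
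\end{cor}

\begin{proof}
Let $A=\Z_{(p)}$. It suffices to show that $\IC(\M_0(d),A)$ has free stalks and costalks. Extension of scalars then works as in Step two. Since $\M_0(d)$ is a cone, its global intersection cohomology is the stalk at the origin.

Suppose first that there is a simple module of dimension $d$. Choose $i$ with $d_i>0$ and take the framing $w=\alpha_i$. Then
\[
n(d)+|d|=\tfrac12\dim\M_0(d)+d_i-1+|d|<p .
\]
Let $S\subset\M_0(d,w)$ be the stratum of modules $T_0\oplus T_1$, where $T_0$ is the simple module at $\infty$ and $T_1$ is simple. Its closure is a copy of $\M_0(d)$. By (L), its slice is $T^*\mathbb P^{d_i-1}$, so $\Ls_S$ is constant of rank one. By Theorem \ref{main theorem}, the complex $\IC(\M_0(d),A)$ is a summand of $\pi_*A[2n(d)]$ and has free stalks and costalks.

In general, $\M_0(d)\cong\prod_t\operatorname{Sym}^{m_t}\M_0(d^t)$, where $d=\sum m_td^t$ and each $d^t$ is the dimension of a simple module \cite[Theorem 1.1]{CB2}. The first case applies to each $d^t$. By freeness, the external product of the corresponding complexes satisfies the strict support conditions. It is therefore the intersection complex of $\prod_t\M_0(d^t)^{m_t}$. The order of $\prod_t\mathfrak S_{m_t}$ is a unit in $A$. So $\IC(\M_0(d),A)$ is the invariant summand of the direct image of this complex under the finite quotient map, and it has free stalks and costalks too.
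\end{proof}

The conclusion about stalks and costalks is local in the analytic topology. Moduli spaces of objects in $2$-Calabi--Yau categories are \'etale locally affine quiver varieties, where $d$ lists the multiplicities of the simple summands \cite{Da}. So the conclusion holds in the following cases.
\begin{itemize}
\item The $\mathrm{GL}_r$ character variety of a closed surface of genus $g\ge2$, for $p>(g-1)r^2+2r$. Here the dimension is $2(g-1)r^2+2$ and $|d|\le r$.
\item The moduli space of semistable sheaves on a projective K3 surface, for a generic polarization and Mukai vector $\mathbf v=m\mathbf v_0$ with $\mathbf v_0$ primitive of positive square, for $p>\frac12\mathbf v^2+2m$. Here the dimension is $\mathbf v^2+2$ and $|d|\le m$.
\end{itemize}

\subsection{Application: Other stability conditions}

\begin{cor}\label{unframed corollary}
Parts \textup{(1)} and \textup{(2)} of Theorem \ref{main theorem} hold for every generic stability condition. They also hold for the unframed map $\M_\theta(d)\to\M_0(d)$, with $d$ indivisible and $\theta$ generic, provided that all primes $p<\frac12\dim\M_\theta(d)+2|d|$ are invertible in $R$.
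\end{cor}

\begin{proof}
For generic $\theta$, the hyperk\"ahler quotient $\M^\circ_\theta(m)$ is diffeomorphic to its generic affine deformation, which does not depend on $\theta$ \cite[\S4]{N94}. Hence it has no homology above the middle degree, and its intersection form is independent of $\theta$. The proof of the theorem now gives the first claim.

For the second claim, let $X$ be an unframed local model with traceless loops, dimension vector $m$ and stability condition $\theta$. Let $H$ be its middle homology. Choose $i$ with $m_i>0$ and add the framing $w=\alpha_i$. Perturb $\theta$ slightly, in the direction for which the nonsplit extensions of the simple module at $\infty$ by the points of $X$ are stable. Call the resulting framed variety with traceless loops $X'$, and its middle homology $H'$.

These extensions form a closed subvariety $B\subset X'$, which is a $\mathbb P^{m_i-1}$-bundle over $X$. It is a Lagrangian correspondence, so its normal bundle in $X'$ restricts to the cotangent bundle on each fiber. Hence $B$ and its transpose define adjoint maps $f:H\to H'$ and $e:H'\to H$ with $ef=\pm m_i$.

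Since $m_i$ is invertible in $R$, the image of $H\otimes R$ is an orthogonal direct summand of $H'\otimes R$, and $f$ rescales the form by a unit. We also have
\[
\tfrac12\dim X'+|m|=\tfrac12\dim X+m_i-1+|m|<\tfrac12\dim\M_\theta(d)+2|d| .
\]
So the form on $H'\otimes R$ is perfect, by Theorem \ref{lattice theorem}, Proposition \ref{weyl proposition} and independence of the stability condition. The form on $H\otimes R$ is then perfect as well, and we conclude as before.
\end{proof}

\end{document}
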